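\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Loss-free decoupling below the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the $\e$ loss from decoupling inequalities in the whole subcritical range and in every dimension.

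Our first result concerns positively curved hypersurfaces in $\R^{d+1}$ and exponents $p<2(d+2)/d$. We prove $\ell^2$ decoupling with a constant independent of the scale, provided that the mass in a frequency slab of width $w$ is $O(w^\kappa)$ for some $\kappa>0$. For every $q>2$, we obtain $\ell^q$ decoupling without loss and without any such hypothesis.

As a consequence, Bourgain's conjectured loss-free Strichartz estimate holds on every flat torus for all data satisfying the slab condition. There is a similar bound for eigenfunctions. The conjecture for arbitrary data is not proved here.

Our last result is unconditional. For the Parsell--Vinogradov system of any degree in $d\geq2$ dimensions, the number of solutions has the same order of magnitude as the number of diagonal solutions throughout the subcritical range.

The proofs combine a weighted form of decoupling with the orthogonality of chords that Cushman, Demeter and Wu used for the parabola.
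\end{abstract}

\maketitle

\section{Introduction}

The diameter-free program of Cushman, Demeter and Wu \cite{CDW1,CDW2} asks what the loss in a decoupling inequality really depends on. For the parabola, they replaced a small power of the scale by a small power of the number of pieces. Below the critical exponent, one expects no loss of either kind.

The model statement is a conjecture of Bourgain \cite{B1}. Write $e(t)=e^{2\pi\mathrm{i}t}$ and
\[
    p_d=\frac{2(d+2)}d.
\]
The conjecture asserts that, with a constant independent of $N$,
\begin{equation}\label{eq:conj}
    \Big\|\sum_{\xi\in\Z^d,\ |\xi|\leq N}a_\xi e(x\cdot\xi+t|\xi|^2)\Big\|_{L^p(\T^{d+1})}
    \leq C_p\|a\|_{2}\qquad(2\leq p<p_d).
\end{equation}
Bourgain and Demeter \cite{BD} proved \eqref{eq:conj} with an extra factor $N^\e$. For $d=1$, both the conjecture and the sharp logarithmic bound at $p=6$ are now known; see \cite{DFGGL} and the discussion in \cite{Lewko}. For $d=2$, Herr and Kwak \cite{HK} reduced the loss to $(\log N)^{1/4}$ for $p\leq4$. Above the critical exponent, the factor $N^\e$ can be removed by the circle method \cite{B1,KV}. That argument treats only the very large values of the sum, which are not the ones that matter when $p<p_d$.

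In this paper, we prove \eqref{eq:conj} for all $d$ and all $p<p_d$, assuming that the mass $|a_\xi|^2$ does not concentrate near hyperplanes. Any power saving is enough. We are not aware of an earlier loss-free bound in this full range for $d\geq2$, even for arbitrary coefficients of modulus one. We begin with the underlying decoupling theorem.

Let $\psi$ be smooth, with positive definite Hessian on $[0,1]^d$, and put $\Phi(\xi)=(\xi,\psi(\xi))$. For a dyadic number $w\leq1$, let $\cP_w$ be the partition of $[0,1]^d$ into dyadic cubes of side $w$. A cube $\tau$ has side $|\tau|$ and center $c_\tau$, and it determines the box
\begin{equation}\label{eq:box}
    \Pi_\tau=\{(\eta,h)\in\R^d\times\R:\ |\eta|_\infty\leq|\tau|,\ |h-\nabla\psi(c_\tau)\cdot\eta|\leq|\tau|^2\}.
\end{equation}
Fix $A\geq1$. We call a family $(f_\theta)_{\theta\in\cP_\delta}$ of $L^2$ functions \emph{admissible} if
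\begin{equation}\label{eq:admissible}
    \supp(\wh f_\theta)\subset\Phi(c_\theta)+A\Pi_\theta.
\end{equation}
For nonnegative weights $(\nu_\theta)_{\theta\in\cP_\delta}$, define
\[
    \nu^*(w)=\sup_{|v|=1,\ a\in\R}\ \sum_{\theta:\ |v\cdot\nabla\psi(c_\theta)-a|\leq w}\nu_\theta.
\]
For the paraboloid, this is the largest mass of a slab of width comparable to $w$.

\begin{theorem}\label{thm:main}
Let $0<\kappa\leq1$ and $B\geq1$. Suppose that $\sum_\theta\nu_\theta\leq1$ and
\begin{equation}\label{eq:slab}
    \nu^*(w)\leq Bw^\kappa\qquad(\delta\leq w\leq1).
\end{equation}
Let $(f_\theta)$ be admissible, with the cubes for which $\nu_\theta=0$ omitted. Then, for $2\leq p<p_d$ and $\e>0$,
\begin{equation}\label{eq:main}
    \Big\|\sum_\theta f_\theta\Big\|_p^p\leq CB^\e\sum_\theta\nu_\theta^{1-p/2}\|f_\theta\|_p^p.
\end{equation}
If also $\|f_\theta\|_\infty^2\leq\nu_\theta$ for every $\theta$, then for all $\lambda\geq1$,
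\begin{equation}\label{eq:level}
    \Big|\Big\{\Big|\sum_\theta f_\theta\Big|>\lambda\Big\}\Big|\leq C(B\lambda)^\e\lambda^{-p_d}\sum_\theta\|f_\theta\|_2^2.
\end{equation}
The constants depend only on $\psi,A,\kappa,\e$ and $p$. In particular, they are independent of $\delta$.
\end{theorem}

If $\nu_\theta$ is proportional to $\|f_\theta\|_p^2$ and has sum one, then \eqref{eq:main} is the $\ell^2$ decoupling inequality with $B^\e$ in place of $\delta^{-\e}$. One can always take $B=\delta^{-\kappa}$, which gives back the subcritical case of \cite{BD}. It is enough to check \eqref{eq:slab} for $w\geq\delta^{c}$, with any fixed $0<c<1$, since it then holds for all $w\geq\delta$ with $c\kappa$ in place of $\kappa$.

The hypothesis disappears when $\ell^2$ is replaced by any $\ell^q$ with $q>2$.

\begin{corollary}\label{cor:lq}
Let $2\leq p<p_d$ and $2<q<\infty$. Every admissible family satisfies
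\[
    \Big\|\sum_\theta f_\theta\Big\|_p\leq C\delta^{-d(\frac12-\frac1q)}\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q},
\]
where $C$ is independent of $\delta$.
\end{corollary}

\subsection{Applications to flat tori}

Let $\mathcal L$ be a lattice of full rank, with dual lattice $\mathcal L^*$. The constants in the next two results may depend on $\mathcal L$, but not on $N$.

\begin{corollary}\label{cor:strichartz}
Let $\mathcal L\subset\R^d$, $N\geq1$ and $2\leq p<p_d$, and put
\[
    u(x,t)=\sum_{\xi\in\mathcal L^*,\ |\xi|\leq N}a_\xi e(x\cdot\xi+t|\xi|^2).
\]
Suppose that, for all unit vectors $v$, all $a\in\R$ and all $N^{-1}\leq w\leq1$,
\begin{equation}\label{eq:slab-torus}
    \sum_{|v\cdot\xi-a|\leq wN}|a_\xi|^2\leq Bw^\kappa\sum_\xi|a_\xi|^2.
\end{equation}
Then
\[
    \|u\|_{L^p((\R^d/\mathcal L)\times[0,1])}\leq C_{p,\kappa,\e}B^\e\Big(\sum_\xi|a_\xi|^2\Big)^{1/2}.
\]
For arbitrary coefficients and $2<q<\infty$, the same norm is at most
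\[
    C_{p,q}N^{d(\frac12-\frac1q)}\Big(\sum_\xi|a_\xi|^q\Big)^{1/q}.
\]
\end{corollary}

Condition \eqref{eq:slab-torus} places no restriction on the phases, and it allows sparse spectra. For example, it holds with $B=O(1)$ for unimodular coefficients on a set of positive density, on the points with prime coordinates, or on a product of sets of integers with missing digits.

On the square torus, Corollary~\ref{cor:strichartz} and the supercritical estimate of \cite{KV} give
\[
    \sup_{|a_\xi|\leq1}\|u\|_p\asymp N^{d/2}+N^{d-(d+2)/p}\qquad(p\geq2,\ p\neq p_d).
\]
The choice $a_\xi=1$ attains this order. Thus the paraboloid has the Hardy--Littlewood majorant property, up to a constant, at each of these exponents. At $p=p_d$ the major arcs produce a logarithmic divergence for $a_\xi=1$, as Bourgain observed for $d=1$. The range $p<p_d$ therefore cannot be enlarged.

\begin{corollary}\label{cor:eigen}
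Let $\mathcal L\subset\R^{d+1}$, $N\geq1$, and
\[
    g(x)=\sum_{\xi\in\mathcal L^*,\ |\xi|=N}a_\xi e(x\cdot\xi).
\]
If \eqref{eq:slab-torus} holds with $a=0$, then on $\R^{d+1}/\mathcal L$,
\[
    \|g\|_p\leq C_{p,\kappa,\e}B^\e\|g\|_2\qquad(2\leq p<p_d).
\]
\end{corollary}

Uniform bounds for toral eigenfunctions were conjectured in \cite{B2}. For recent results without a hypothesis on the coefficients, see \cite{XZ} for the two-dimensional torus and \cite{Pezzi} for large $p$ in high dimensions.

\begin{remark}
We do not expect \eqref{eq:slab-torus} to be necessary, and we have not been able to remove it. What our result says about arbitrary data is an inverse theorem. Suppose that the left side of \eqref{eq:conj} equals $D\|a\|_2$. Then, for every $\kappa,\e>0$, some slab of width $wN$ carries a proportion at least $(D/C_{p,\kappa,\e})^{1/\e}w^\kappa$ of the mass, unless $D\leq C_{p,\kappa,\e}$. A counterexample to \eqref{eq:conj} would thus have to concentrate near hyperplanes more strongly than any power law allows.
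\end{remark}

\subsection{The Parsell--Vinogradov systems}

Our last result involves no non-concentration hypothesis. Let $d,k\geq2$ and
\begin{equation}\label{eq:PV}
    \Phi(\xi)=(\xi^\alpha)_{1\leq|\alpha|\leq k}\in\R^n,\qquad n=\binom{d+k}k-1.
\end{equation}
Let $J_s(X)$ count the solutions of
\[
    \Phi(\xi_1)+\dots+\Phi(\xi_s)=\Phi(\xi_{s+1})+\dots+\Phi(\xi_{2s}),\qquad\xi_i\in\{1,\dots,X\}^d.
\]
Put
\[
    \cK_j=\frac{jk}{j+1}\binom{k+j}j,\qquad
    p_{d,k}=\min_{d/2<j\leq d}\frac{2(\cK_j+j-d)}{2j-d}.
\]
For instance, $p_{2,k}=k(k+1)(k+2)/3$. Guo and Zhang \cite{GZ} proved that $J_s(X)\leq C_\e X^{sd+\e}$ for $2s\leq p_{d,k}$. For $2s>p_{d,k}$, the lower bound of Parsell, Prendiville and Wooley \cite{PPW} exceeds $X^{sd}$ by a power of $X$.

\begin{theorem}\label{thm:PV}
For $2\leq p<p_{d,k}$ and arbitrary complex coefficients,
\begin{equation}\label{eq:PV-sum}
    \int_{[0,1]^n}\Big|\sum_{\xi\in\{1,\dots,X\}^d}a_\xi e(x\cdot\Phi(\xi))\Big|^pdx\leq C_{d,k,p}X^{d(\frac p2-1)}\sum_\xi|a_\xi|^p.
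\end{equation}
In particular, $J_s(X)\asymp X^{sd}$ whenever $2s<p_{d,k}$.
\end{theorem}

This determines the order of magnitude of $J_s(X)$ for every subcritical $s$.

\subsection{Motivation and organization}

Our starting point is the proof of parabola decoupling in \cite[Section 5]{CDW2}. There, chords from different arcs point in different directions. As a result, the oscillating parts of the functions $|f_\tau|^2$ are orthogonal. In higher dimensions, a given chord direction is shared by all caps along a hyperplane, so orthogonality survives to the extent that slabs have small mass. This gives a power gain for the square function (Proposition~\ref{prop:chords}). The separation of a square function into high and low frequencies goes back to \cite{GSW,GMW}.

To pass from the square function to the function itself, \cite{CDW2} uses interlacing. We use the critical decoupling theorem instead, in a form with a negative power of the square function as a weight (Proposition~\ref{prop:weighted}). This is a variant of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, found independently by Du and Zhang. For another weighted formulation, see \cite{CIW}.

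The point is that both estimates can be applied at a scale that depends on the level $\lambda$ and not on $\delta$. The loss in the critical theorem then becomes $\lambda^\e$, which is harmless below the critical exponent.

Section~\ref{sec:geometry} contains the geometry and the known decoupling theorems. Section~\ref{sec:two} proves the two propositions. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:PV} in Section~\ref{sec:PV}.

We write $X\ll Y$ for $X\leq CY$, and $X\asymp Y$ when also $Y\ll X$. Constants may depend on $\Phi$, $A$, $\kappa$ and the exponents. They never depend on $\delta$, $B$, the weights or the functions.

\subsection{AI usage}
The arguments and the text were produced by an AI system (Claude), starting from \cite{CDW2}.

\section{The geometry of the caps}\label{sec:geometry}

\subsection{Boxes and chords}

We treat the two settings together. In the hypersurface case, put $n=d+1$ and $k=2$, and let $\pi$ be the identity map. In the Parsell--Vinogradov case \eqref{eq:PV}, put $\psi(\xi)=|\xi|^2$ and
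\[
    \Pi_\tau=\Big\{\sum_{1\leq|\alpha|\leq k}y_\alpha|\tau|^{|\alpha|}\partial^\alpha\Phi(c_\tau):|y_\alpha|\leq1\Big\}.
\]
Let $\pi:\R^n\to\R^{d+1}$ be the linear surjection with $\pi\Phi(\xi)=(\xi,\psi(\xi))$. It maps $\Pi_\tau$ into a fixed dilate of the box \eqref{eq:box}. In both cases, admissibility is defined by \eqref{eq:admissible}.

\begin{lemma}\label{lem:nest}
If $\sigma\subset\tau$ are dyadic cubes with $|\tau|=K|\sigma|$, then
\[
    \Phi(c_\sigma)-\Phi(c_\tau)\in C\Pi_\tau,\qquad\Pi_\sigma\subset C\Pi_\tau,\qquad K^{-k}\Pi_\tau\subset C\Pi_\sigma.
\]
\end{lemma}

\begin{proof}
The first inclusion is Taylor's formula. For a hypersurface, the other two follow from $|\nabla\psi(c_\sigma)-\nabla\psi(c_\tau)|\ll|\tau|$.

For \eqref{eq:PV}, expand the derivatives at one center about the other. In this way, $|\tau|^{|\alpha|}\partial^\alpha\Phi$ at either center becomes a combination of the vectors $|\tau|^{|\alpha'|}\partial^{\alpha'}\Phi$ at the other, with bounded coefficients. It remains to note that $K^{-k}|\tau|^{|\alpha|}\leq|\sigma|^{|\alpha|}\leq|\tau|^{|\alpha|}$.
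\end{proof}

\begin{lemma}\label{lem:chord}
Let $(f_\theta)$ be admissible, and let $\theta,\theta'\in\cP_\delta$ lie in a dyadic cube $\sigma$. Suppose that $\zeta$ belongs to the Fourier support of $f_\theta\overline{f_{\theta'}}$, and write $\pi\zeta=(\eta,h)$. Then
\[
    |\eta-(c_\theta-c_{\theta'})|\ll\delta,\qquad|h-\nabla\psi(c_\sigma)\cdot\eta|\ll|\sigma|(|\eta|+\delta).
\]
\end{lemma}

\begin{proof}
The vector $\pi\zeta$ is the sum of the chord $(c_\theta-c_{\theta'},\psi(c_\theta)-\psi(c_{\theta'}))$ and of two vectors from $A\pi\Pi_\theta$ and $A\pi\Pi_{\theta'}$. This gives the first bound. The linear form $h-\nabla\psi(c_\sigma)\cdot\eta$ is $O(|\sigma||c_\theta-c_{\theta'}|)$ on the chord and $O(|\sigma|\delta)$ on the other two vectors.
\end{proof}

The function $v\cdot\nabla\psi$ increases at a rate $\gg1$ in the direction $v$. Hence, for every dyadic cube $\tau$,
\begin{equation}\label{eq:slab-volume}
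    \vol\{\xi\in\tau:|v\cdot\nabla\psi(\xi)-a|\leq w\}\ll w|\tau|^{d-1}.
\end{equation}
In particular, the uniform weights $\nu_\theta=\delta^d$ satisfy $\nu^*(w)\ll w$ for $w\geq\delta$.

\subsection{The known decoupling theorems}

Write $\cP_w(\tau)$ for the cubes of $\cP_w$ inside $\tau$. Let $K$ be dyadic, and let $v_\sigma$, $\sigma\in\cP_{|\tau|/K}(\tau)$, have Fourier support in $\Phi(c_\sigma)+A'\Pi_\sigma$. We use two results from the literature. Both are stated after the usual affine rescaling of $\tau$, and their constants are independent of $\tau$ and $K$.

The theorem of Bourgain and Demeter \cite[Theorem 1.1 and Section 7]{BD} gives
\begin{equation}\label{eq:BD}
    \Big\|\sum_\sigma v_\sigma\Big\|_{p_d}\leq C_{A',\e}K^\e\Big(\sum_\sigma\|v_\sigma\|_{p_d}^2\Big)^{1/2}.
\end{equation}
In the Parsell--Vinogradov case, \eqref{eq:BD} follows from the case of the paraboloid by using $\pi$ and Fubini's theorem. In that case we also have the theorem of Guo and Zhang \cite{GZ}, in the form given in \cite{GZK}. For $p=p_{d,k}$, it states that
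\begin{equation}\label{eq:GZ}
    \Big\|\sum_\sigma v_\sigma\Big\|_p\leq C_{A',\e}K^{d(\frac12-\frac1p)+\e}\Big(\sum_\sigma\|v_\sigma\|_p^p\Big)^{1/p}.
\end{equation}

Now let $(\nu_\theta)$ be positive weights with sum one. For dyadic cubes $\sigma\subset\tau$ of side at least $\delta$, put
\[
    \nu_\tau=\sum_{\theta\subset\tau}\nu_\theta,\qquad\nu_{\sigma|\tau}=\nu_\sigma/\nu_\tau.
\]
We call $(q,p)$ a \emph{decoupling pair} for $\nu$ if, for all $v_\sigma$ as above with $|\sigma|\geq\delta$,
\begin{equation}\label{eq:pair}
    \Big\|\sum_\sigma\nu_{\sigma|\tau}^{1/2}v_\sigma\Big\|_p\leq C_{A',\e}K^\e\Big(\sum_\sigma\nu_{\sigma|\tau}\|v_\sigma\|_p^q\Big)^{1/q},
\end{equation}
with a constant independent of $\delta$ and $\nu$. By \eqref{eq:BD}, $(2,p_d)$ is a decoupling pair for every $\nu$.

\begin{lemma}\label{lem:pairs}
In the Parsell--Vinogradov case, let $0<\vartheta<1$ and
\[
    \frac1{p(\vartheta)}=\frac{1-\vartheta}{p_d}+\frac\vartheta{p_{d,k}},\qquad
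    \frac1{q(\vartheta)}=\frac{1-\vartheta}2+\frac\vartheta{p_{d,k}}.
\]
Then $(q(\vartheta),p(\vartheta))$ is a decoupling pair for the uniform weights, and $2<q(\vartheta)<p(\vartheta)$.
\end{lemma}

\begin{proof}
Let $P_\sigma$ be a smooth Fourier projection whose multiplier equals $1$ on $\Phi(c_\sigma)+A'\Pi_\sigma$ and is supported in $\Phi(c_\sigma)+2A'\Pi_\sigma$. Its kernel has bounded $L^1$ norm. Apply \eqref{eq:BD} and \eqref{eq:GZ} to the operator $(v_\sigma)\mapsto\sum_\sigma P_\sigma v_\sigma$, and interpolate. Its norm from $\ell^{q(\vartheta)}L^{p(\vartheta)}$ to $L^{p(\vartheta)}$ is at most $C_\e K^{d(1/2-1/q(\vartheta))+\e}$. This is \eqref{eq:pair} with $\nu_{\sigma|\tau}=K^{-d}$.
\end{proof}

\section{Two estimates involving the square function}\label{sec:two}

Fix positive weights with sum one, and an admissible family. Put
\[
    f_\tau=\sum_{\theta\subset\tau}f_\theta,\qquad u_\tau=\nu_\tau^{-1/2}f_\tau.
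\]
Then $u_\tau=\sum_{\sigma\in\cP_w(\tau)}\nu_{\sigma|\tau}^{1/2}u_\sigma$. By Lemma~\ref{lem:nest}, the Fourier support of $u_\tau$ lies in $\Phi(c_\tau)+C\Pi_\tau$.

In this section, $\tau$ is a dyadic cube and $w=|\tau|/R\geq\delta$ is dyadic. Given probability densities $\omega_\sigma$ on $\R^n$, we consider the averaged square function
\begin{equation}\label{eq:G}
    G=\sum_{\sigma\in\cP_w(\tau)}\nu_{\sigma|\tau}\,|u_\sigma|^2*\omega_\sigma.
\end{equation}

\subsection{Decoupling with a weight}

\begin{proposition}\label{prop:weighted}
Let $(q,p)$ be a decoupling pair with $2\leq q<p$, and let $0<s\leq p/q-1$. For every $\e>0$, the densities $\omega_\sigma$ can be chosen so that
\[
    \int|u_\tau|^pG^{-s}\leq C_\e R^\e\sum_{\sigma\in\cP_w(\tau)}\nu_{\sigma|\tau}\int|u_\sigma|^{p-2s}.
\]
\end{proposition}

\begin{proof}
Put $L=\lceil1/\e\rceil$, and let $K$ be the least power of two with $K^L\geq R$. We pass from side $|\tau|$ to side $w$ in at most $L$ steps, each of which divides the side by at most $K$.

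For a cube $\rho$, define the norm $|z|_\rho=\sup_{\zeta\in\Pi_\rho}|z\cdot\zeta|$. Let $\omega_\sigma$ be the probability density proportional to
\[
    (1+K^{-k}|z|_\sigma)^{-n-1}.
\]
Put $G_\sigma=|u_\sigma|^2*\omega_\sigma$. For a cube $\rho\subset\tau$ of side at least $w$, put
\[
    G_\rho=\sum_{\sigma\in\cP_w(\rho)}\nu_{\sigma|\rho}G_\sigma,
\]
so that $G_\tau=G$. We omit the cubes $\rho$ in which every $u_\sigma$ vanishes. For the remaining ones, $G_\rho$ is positive everywhere.

We can write $u_\sigma=u_\sigma*\phi_\sigma$, where
\[
    |\phi_\sigma(z)|\ll\vol(\Pi_\sigma)(1+|z|_\sigma)^{-n-1}\ll K^{kn}\omega_\sigma(z).
\]
The first bound gives $\|\phi_\sigma\|_1\ll1$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:majorant}
    |u_\sigma|^2\ll K^{kn}G_\sigma.
\end{equation}

Consider one step, from a cube $\rho$ to its children $\rho'$. Let $H$ be $G_\rho$ or one of the $G_{\rho'}$. Lemma~\ref{lem:nest} gives $|y|_\sigma\ll|y|_\rho$ for $\sigma\subset\rho$, and therefore
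\begin{equation}\label{eq:slow}
    H(z+y)\ll(1+K^{-k}|y|_\rho)^{n+1}H(z).
\end{equation}
Let $\chi$ be obtained from a fixed Schwartz function by a linear change of variables, so that $\supp(\wh\chi)\subset K^{-k}\Pi_\rho$, and normalized by $\|\chi\|_p=1$. Put $\chi_y=\chi(\cdot-y)$. By \eqref{eq:slow}, we have $\int|\chi_y(z)|^pH(y)^{-s}dy\asymp H(z)^{-s}$. Thus, for every $F$,
\begin{equation}\label{eq:localize}
    \int H(y)^{-s}\|\chi_yF\|_p^p\,dy\asymp\int|F|^pH^{-s}.
\end{equation}

By Lemma~\ref{lem:nest}, $\chi_yu_{\rho'}$ has Fourier support in $\Phi(c_{\rho'})+C\Pi_{\rho'}$. Put $t=sq/(p-q)$, so that $0<t\leq1$. We apply \eqref{eq:pair} and then H\"older's inequality:
\begin{align*}
    \|\chi_yu_\rho\|_p^p
    &\leq C_\e K^{\e p}\Big(\sum_{\rho'}\nu_{\rho'|\rho}\|\chi_yu_{\rho'}\|_p^q\Big)^{p/q}\\
    &\leq C_\e K^{\e p}\Big(\sum_{\rho'}\nu_{\rho'|\rho}G_{\rho'}(y)^{-s}\|\chi_yu_{\rho'}\|_p^p\Big)\Big(\sum_{\rho'}\nu_{\rho'|\rho}G_{\rho'}(y)^t\Big)^{s/t}.
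\end{align*}
By Jensen's inequality, the last factor is at most $G_\rho(y)^s$. Divide by it, integrate in $y$, and use \eqref{eq:localize} on both sides. We obtain
\[
    \int|u_\rho|^pG_\rho^{-s}\leq C_\e K^{\e p}\sum_{\rho'}\nu_{\rho'|\rho}\int|u_{\rho'}|^pG_{\rho'}^{-s}.
\]

Iterate this inequality and finish with \eqref{eq:majorant}. Since $K\leq2R^{1/L}$, the total loss is
\[
    C_\e K^{\e pL+kns}\leq C_\e R^{(p+kns)\e}.
\]
It remains to rename $\e$.
\end{proof}

\subsection{Orthogonality of chords}

Define
\[
    \beta(\tau,w)=\sup_{|v|=1,\ a\in\R}\ \sum_{\substack{\sigma\in\cP_w(\tau)\\|v\cdot\nabla\psi(c_\sigma)-a|\leq w}}\nu_{\sigma|\tau}.
\]
A slab of width $Cw$ is covered by $O(1)$ slabs of width $w$. Consequently,
\begin{equation}\label{eq:beta}
    \beta(\tau,w)\ll\nu^*(w)/\nu_\tau.
\end{equation}

\begin{proposition}\label{prop:chords}
For each $1<r<\infty$, there is $b=b(r)>0$ with the following property. For any choice of the densities in \eqref{eq:G}, we can write $G=G^\lo+G^\hi$ so that
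\begin{gather}
    \|G^\lo\|_\infty\leq C_0\max_\theta\|u_\theta\|_\infty^2,\qquad
    \|G^\lo\|_r^r\ll\sum_{\theta\subset\tau}\nu_{\theta|\tau}\|u_\theta\|_{2r}^{2r},\label{eq:lo}\\
    \|G^\hi\|_r^r\ll\beta(\tau,w)^b\sum_{\sigma\in\cP_w(\tau)}\nu_{\sigma|\tau}\|u_\sigma\|_{2r}^{2r}.\label{eq:hi}
\end{gather}
The constants are independent of the densities.
\end{proposition}

\begin{proof}
Write $\pi\zeta=(\eta,h)$. Fix $\varphi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball, and let $Q$ have multiplier $\varphi(\eta/\delta)$. Then $Q$ is convolution with a measure $m$ of bounded total variation. Put $G^\lo=QG$.

By Lemma~\ref{lem:chord}, $Q(f_\theta\overline{f_{\theta'}})=0$ unless $|c_\theta-c_{\theta'}|\ll\delta$. Each $\theta$ has $O(1)$ such neighbors. Therefore,
\[
    |G^\lo|\ll\sum_{\sigma\in\cP_w(\tau)}\sum_{\theta\subset\sigma}\nu_{\theta|\tau}\,|u_\theta|^2*|m|*\omega_\sigma.
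\]
This proves \eqref{eq:lo}, by the inequalities of Young and Jensen.

Next, $G^\hi=\sum_\sigma\nu_{\sigma|\tau}O_\sigma$, where
\[
    O_\sigma=(1-Q)(|u_\sigma|^2*\omega_\sigma),\qquad\|O_\sigma\|_r\ll\|u_\sigma\|_{2r}^2.
\]
On the Fourier support of $O_\sigma$ we have $|\eta|\geq\delta$. Lemma~\ref{lem:chord} then gives
\[
    |h-\nabla\psi(c_\sigma)\cdot\eta|\leq C_1w|\eta|.
\]
Choose $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $M_\sigma$ have multiplier
\[
    m_\sigma(\zeta)=\chi_0\Big(\frac{h-\nabla\psi(c_\sigma)\cdot\eta}{C_1w|\eta|}\Big).
\]
Then $M_\sigma O_\sigma=O_\sigma$. A linear change of variables turns $m_\sigma$ into $\chi_0(h/|\eta|)$, which is homogeneous of degree zero and smooth on $\R^{d+1}\setminus\{0\}$. By Mikhlin's theorem, the operators $M_\sigma$ are uniformly bounded on $L^{r_0}$ for each $1<r_0<\infty$.

Consider the operator
\[
    T(F_\sigma)=\sum_\sigma\nu_{\sigma|\tau}M_\sigma F_\sigma,
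\]
acting on functions of $(\sigma,z)$ with the measure $\nu_{\sigma|\tau}\otimes dz$. By Jensen's inequality, $T$ maps $L^{r_0}$ to $L^{r_0}(\R^n)$ with norm $O(1)$.

Now fix $\zeta$ with $\eta\neq0$. If $m_\sigma(\zeta)\neq0$, then
\[
    \Big|\frac\eta{|\eta|}\cdot\nabla\psi(c_\sigma)-\frac h{|\eta|}\Big|\leq2C_1w.
\]
It follows that $\sum_\sigma\nu_{\sigma|\tau}|m_\sigma(\zeta)|^2\ll\beta(\tau,w)$. Cauchy--Schwarz and Plancherel's theorem show that the norm of $T$ on $L^2$ is $O(\beta(\tau,w)^{1/2})$.

If $r\neq2$, choose $r_0$ so that $r$ lies strictly between $2$ and $r_0$, and interpolate. Since $G^\hi=T(O_\sigma)$, this proves \eqref{eq:hi}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first prove \eqref{eq:level}. Replace $\nu_\theta$ by $\nu_\theta+\delta^d$, and normalize the sum to be one. By \eqref{eq:slab-volume}, this changes $B$ by a bounded factor. Also replace $f_\theta$ by $f_\theta/\sqrt2$. This is harmless, because for bounded $\lambda$, \eqref{eq:level} follows from Chebyshev's inequality and orthogonality. We may thus assume that
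\begin{equation}\label{eq:normalized}
    \nu_\tau\geq\tfrac12|\tau|^d\quad(|\tau|\geq\delta),\qquad\|u_\theta\|_\infty\leq1.
\end{equation}
Put
\[
    W_\tau=\sum_{\theta\subset\tau}\nu_{\theta|\tau}\|u_\theta\|_2^2.
\]
The Fourier supports of the $f_\theta$ have bounded overlap, so $\|u_\tau\|_2^2\ll W_\tau$. Moreover, $W_\tau=\sum_{\sigma\in\cP_w(\tau)}\nu_{\sigma|\tau}W_\sigma$.

\subsection{A recurrence for an exponent close to two}

To use Proposition~\ref{prop:chords}, we need to control the functions $u_\sigma$ in some space better than $L^2$. The restriction of $\nu$ to a small cube may be very concentrated at the next few scales. We therefore take steps of rapidly increasing length, and compensate by taking the exponent close to $2$.

Fix an integer $m$ with $m\kappa\geq d+2$. Define $p_0\in(2,p_d)$ by
\[
    p_d-p_0=m(p_0-2).
\]
Let $r=p_0/2$, and take $b=b(r)$ and $C_0\geq1$ from Proposition~\ref{prop:chords}. Put
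\[
    b'=b(1-p_0/p_d),\qquad\gamma=\min\{b'/m,\ b\kappa/2\}.
\]

\begin{lemma}\label{lem:small}
There are constants $M\geq1$ and $0<w_0\leq1/2$ such that
\[
    \|u_\tau\|_{p_0}^{p_0}\leq M|\tau|^{-\gamma}W_\tau\qquad\text{whenever }\delta\leq|\tau|\leq\min\{w_0,B^{-1}\}.
\]
\end{lemma}

\begin{proof}
Let $D(w)$ be the least constant such that $\|u_\tau\|_{p_0}^{p_0}\leq D(w)W_\tau$ for all $\tau\in\cP_w$. By \eqref{eq:normalized}, $D(\delta)\leq1$.

Let $\tau\in\cP_w$, with $\delta<w\leq\min\{1/2,B^{-1}\}$, and put $w'=\max\{w^m,\delta\}$. Apply Proposition~\ref{prop:weighted} to $\tau$ and its subcubes of side $w'$, with the pair $(2,p_d)$ and with $s=(p_d-p_0)/2$. Since $w/w'\leq w^{-m}$, we may choose $\e$ so that
\begin{equation}\label{eq:I}
    I:=\int|u_\tau|^{p_d}G^{-s}\ll w^{-\gamma/2}D(w')W_\tau.
\end{equation}

Put $\Lambda=w^{-\gamma/(p_0-2)}$, and cover $\R^n$ by the sets
\[
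    E_1=\{|u_\tau|\leq\Lambda\},\qquad E_2=\{|u_\tau|>\Lambda,\ G\leq2C_0\},\qquad E_3=\{G>2C_0\}.
\]
On the first two,
\[
    \int_{E_1}|u_\tau|^{p_0}\ll\Lambda^{p_0-2}W_\tau=w^{-\gamma}W_\tau,\qquad
    \int_{E_2}|u_\tau|^{p_0}\ll\Lambda^{p_0-p_d}I=w^{m\gamma}I.
\]

If $w'=\delta$, then $G\leq1$ and $E_3$ is empty. Otherwise $w'=w^m$. Then \eqref{eq:slab}, \eqref{eq:beta} and \eqref{eq:normalized} give
\[
    \beta(\tau,w')\ll Bw^{m\kappa-d}\leq w.
\]
On $E_3$ we have $G\leq2|G^\hi|$, by \eqref{eq:lo}. Hence \eqref{eq:hi} gives $\int_{E_3}G^r\ll w^bD(w')W_\tau$. By H\"older's inequality and \eqref{eq:I},
\[
    \int_{E_3}|u_\tau|^{p_0}\leq I^{p_0/p_d}\Big(\int_{E_3}G^r\Big)^{1-p_0/p_d}\ll w^{b'-\gamma/2}D(w')W_\tau.
\]
Since $b'\geq m\gamma$, the three estimates combine to give
\begin{equation}\label{eq:recurrence}
    D(w)\leq C_2w^{-\gamma}+C_2w^{m\gamma-\gamma/2}D(w'),
\end{equation}
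for some constant $C_2\geq1$.

Take $M=2C_2$, and choose $w_0\leq1/2$ with $C_2w_0^{\gamma/2}\leq1/2$. We use induction on the side length, starting at $\delta$. Since $w'<w$, the induction hypothesis gives $D(w')\leq Mw^{-m\gamma}$. For $w\leq w_0$, \eqref{eq:recurrence} now yields
\[
    D(w)\leq C_2w^{-\gamma}+C_2Mw^{-\gamma/2}\leq Mw^{-\gamma}.\qedhere
\]
\end{proof}

\subsection{The level set estimate}

Let $\tau=[0,1]^d$. Then $u_\tau=f:=\sum_\theta f_\theta$ and $W_\tau=W:=\sum_\theta\|f_\theta\|_2^2$. Fix $\lambda\geq1$, and put
\[
    M_1=\max\Big\{\frac2\kappa,\frac{2p_d}{b\kappa}\Big\}.
\]
Let $w$ be the largest dyadic number not exceeding $\min\{w_0,(B\lambda)^{-M_1}\}$. If this number is less than $\delta$, take $w=\delta$ instead. In both cases, $w^{-1}\ll(B\lambda)^{M_1}$.

Apply Proposition~\ref{prop:weighted} at side $w$, with the pair $(2,p_d)$, with $s=p_d/2-1$, and with $\e/M_1$ in place of $\e$. The exponent on its right side is $2$, so
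\[
    \int|f|^{p_d}G^{1-p_d/2}\leq C_\e(B\lambda)^\e W.
\]
Consequently,
\begin{equation}\label{eq:small-G}
    |\{|f|>\lambda,\ G\leq2C_0\}|\leq C_\e(B\lambda)^\e\lambda^{-p_d}W.
\end{equation}

If $w=\delta$, then $G\leq1$ and we are done. Otherwise $w\leq\min\{w_0,B^{-1}\}$, and Lemma~\ref{lem:small} applies to the cubes of side $w$. Together with Proposition~\ref{prop:chords} and \eqref{eq:beta}, it gives
\[
    |\{G>2C_0\}|\ll\|G^\hi\|_r^r\ll(Bw^\kappa)^bw^{-\gamma}W\leq B^bw^{b\kappa/2}W\leq\lambda^{-p_d}W.
\]
Adding this to \eqref{eq:small-G} proves \eqref{eq:level}.

\subsection{The strong type estimate}

We return to the original weights. Let $P_\theta$ be smooth projections as in Lemma~\ref{lem:pairs}, with $A'=A$. Define
\[
    Sv=\sum_\theta\nu_\theta^{1/2}P_\theta v_\theta
\]
for functions $v$ of $(\theta,z)$, with the measure $\mu=\nu_\theta\otimes dz$. Bounded overlap shows that $S$ is bounded from $L^2(\mu)$ to $L^2$.

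Suppose that $|v|\leq\mathbf 1_E$. For a small constant $c$, the functions $c\nu_\theta^{1/2}P_\theta v_\theta$ satisfy the hypotheses of \eqref{eq:level}, with $2A$ in place of $A$. The sum of their squared $L^2$ norms is $O(\mu(E))$. Let $p<p_1<p_d$ and $\e<p_d-p_1$. We integrate \eqref{eq:level} over $\lambda\geq1$, and use the $L^2$ bound for the smaller values. This gives
\[
    \|Sv\|_{p_1}^{p_1}\leq C_\e B^\e\mu(E).
\]
By the Marcinkiewicz theorem for restricted weak type operators \cite[Chapter V]{SW}, $S$ is bounded from $L^p(\mu)$ to $L^p$, and the $p$-th power of its norm is at most $C_\e B^\e$. Taking $v_\theta=\nu_\theta^{-1/2}f_\theta$ proves \eqref{eq:main}, and with it Theorem~\ref{thm:main}.

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:lq}]
Put
\[
    S_q=\delta^{-d(\frac12-\frac1q)}\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q}.
\]
Then $S_2\leq S_q$, and we may assume $S_2>0$. Take $\nu_\theta=\|f_\theta\|_p^2/S_2^2$. By \eqref{eq:slab-volume}, a slab of width $w\geq\delta$ contains $O(w\delta^{-d})$ centers. H\"older's inequality gives
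\[
    \nu^*(w)\ll(S_q/S_2)^2w^{1-2/q}.
\]
Theorem~\ref{thm:main} with $\e=1$ now gives $\|\sum_\theta f_\theta\|_p^p\ll S_q^2S_2^{p-2}\leq S_q^p$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:strichartz} and \ref{cor:eigen}]
Let $Y\subset[0,1]^d$ have $O(1)$ points in each cube of $\cP_\delta$, and assign each point to one cube containing it. Suppose that $\sum_{y\in Y}|a_y|^2\leq1$, and that $\nu_\theta=\sum_{y\in\theta}|a_y|^2$ satisfies \eqref{eq:slab}. Choose a Schwartz function $\varphi$ with compact Fourier support and with $|\varphi|\geq1$ on a fixed ball $B(0,C)$. The functions
\[
    f_\theta(z)=\varphi(\delta^2z)\sum_{y\in\theta}a_ye(z\cdot\Phi(y))
\]
are admissible, and $\|f_\theta\|_p^p\ll\nu_\theta^{p/2}\delta^{-2(d+1)}$. By \eqref{eq:main},
\begin{equation}\label{eq:discrete}
    \delta^{2(d+1)}\int_{|z|\leq C\delta^{-2}}\Big|\sum_{y\in Y}a_ye(z\cdot\Phi(y))\Big|^pdz\leq C_\e B^\e.
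\end{equation}

Let $y_0$ be the center of $[0,1]^d$, and take $\delta\asymp N^{-1}$. For Corollary~\ref{cor:strichartz}, put
\[
    y=y_0+\frac\xi{2N},\qquad\psi(y)=|y-y_0|^2,\qquad z=(2Nx,4N^2t).
\]
Condition \eqref{eq:slab-torus} gives \eqref{eq:slab} with $O(B)$ in place of $B$. The domain in \eqref{eq:discrete} contains the region $|x|\ll N$, $0\leq t\leq1$, which has comparable volume. Periodicity in $x$ proves the first assertion. The second follows in the same way from Corollary~\ref{cor:lq}.

For Corollary~\ref{cor:eigen}, split the unit sphere into $O(1)$ pieces. After a rotation, each piece is contained in the set of points
\[
    (\xi',\xi_{d+1})=\big(d^{-1/2}(y-y_0),\psi(y)\big),\qquad\psi(y)=-\sqrt{1-|y-y_0|^2/d},
\]
with $y\in[0,1]^d$. Here $\nabla\psi(y)=-d^{-1/2}\xi'/\xi_{d+1}$. Thus $|v\cdot\nabla\psi(y)-a|\leq w$ places the point within $O(w)$ of a great subsphere, and the hypothesis gives \eqref{eq:slab}. Apply \eqref{eq:discrete} to each piece and use periodicity.
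\end{proof}

\section{Proof of Theorem \ref{thm:PV}}\label{sec:PV}

We now work with \eqref{eq:PV} and the uniform weights $\nu_\theta=\delta^d$. Since $\cK_j\geq j(j+2)$, we have $p_{d,k}\geq6>p_d$. In the range $p_d<p<p_{d,k}$, the inequality \eqref{eq:BD} is no longer available at the exponent $p$. It is enough that Lemma~\ref{lem:pairs} provides pairs with $q<p$.

\subsection{The recurrence}

\begin{proposition}\label{prop:PV}
Let $p_d<p<p_{d,k}$. Every admissible family satisfies
\[
    \Big\|\sum_\theta f_\theta\Big\|_p^p\ll\delta^{-d(\frac p2-1)}\sum_\theta\|f_\theta\|_p^p.
\]
\end{proposition}

\begin{proof}
Write $p=p(\vartheta)$ as in Lemma~\ref{lem:pairs}. Since $q(\vartheta)<p(\vartheta)$, a slight increase of $\vartheta$ gives a decoupling pair $(q_1,p_1)$ with
\[
    0<s:=\frac{p_1-p}2\leq\frac{p_1}{q_1}-1.
\]
Put $t=p/p_1<1$ and $r=p/2$, and take $b=b(r)$ from Proposition~\ref{prop:chords}. Define
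\[
    V_\tau=\sum_{\theta\subset\tau}\nu_{\theta|\tau}\|u_\theta\|_p^p.
\]
Let $D$ be the least constant such that $\|u_\tau\|_p^p\leq DV_\tau$ for all dyadic cubes of side at least $\delta$. It is finite, and our task is to bound it independently of $\delta$.

Let $R$ be a dyadic constant, to be chosen. If $|\tau|<R\delta$, the triangle inequality gives $\|u_\tau\|_p^p\leq R^{dp/2}V_\tau$.

Suppose that $|\tau|\geq R\delta$, and put $w=|\tau|/R$. Proposition~\ref{prop:weighted} gives
\[
    \int|u_\tau|^{p_1}G^{-s}\leq C_\e R^\e DV_\tau.
\]
By \eqref{eq:slab-volume}, $\beta(\tau,w)\ll R^{-1}$. Hence Proposition~\ref{prop:chords} gives
\[
    \int G^{r}\ll(1+R^{-b}D)V_\tau.
\]
By H\"older's inequality,
\[
    \|u_\tau\|_p^p\leq\Big(\int|u_\tau|^{p_1}G^{-s}\Big)^t\Big(\int G^r\Big)^{1-t}
    \leq C_\e R^\e\big(D^t+R^{-b(1-t)}D\big)V_\tau.
\]
Taking the maximum over $\tau$, we obtain
\[
    D\leq R^{dp/2}+C_\e R^\e D^t+C_\e R^{\e-b(1-t)}D.
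\]
Choose $\e=b(1-t)/2$, and then choose $R$ so large that the last term is at most $D/2$. Thus $D\ll1+D^t$. Since $t<1$, it follows that $D\ll1$. The case $\tau=[0,1]^d$ is the proposition.
\end{proof}

\subsection{The counting consequence}

Let $p_d<p<p_{d,k}$, and choose a dyadic $\delta$ with $X\leq\delta^{-1}<2X$. Assign each point $\delta\xi$ to a cube $\theta\in\cP_\delta$ containing it. Each cube receives $O(1)$ points. Let $\varphi$ be a Schwartz function with compact Fourier support and with $|\varphi|\geq1$ on $[0,1]^n$. By Taylor's formula and Lemma~\ref{lem:nest}, the functions
\[
    f_\theta(z)=\varphi(\delta^kz)\sum_{\delta\xi\in\theta}a_\xi e(z\cdot\Phi(\delta\xi))
\]
are admissible. They satisfy
\[
    \sum_\theta\|f_\theta\|_p^p\ll\delta^{-kn}\sum_\xi|a_\xi|^p.
\]
The full exponential sum has period $\delta^{-|\alpha|}$ in the variable $z_\alpha$, and this period divides $\delta^{-k}$. Its $p$-th moment over $[0,\delta^{-k}]^n$ is therefore $\delta^{-kn}$ times the left side of \eqref{eq:PV-sum}. Proposition~\ref{prop:PV} now proves \eqref{eq:PV-sum}. The range $2\leq p\leq p_d$ follows by interpolation with Parseval's identity.

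Finally, take $a_\xi=1$ and $p=2s$. The left side of \eqref{eq:PV-sum} is then $J_s(X)$, so $J_s(X)\ll X^{sd}$. The diagonal solutions give $J_s(X)\geq X^{sd}$. This completes the proof of Theorem~\ref{thm:PV}.

\end{document}
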